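# One force–one solution for multidimensional potential Burgers turbulence in the whole space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the potential Burgers equation
$$\partial_t\mathbf u+(\mathbf u\cdot\nabla)\mathbf u-\nu\Delta\mathbf u=\sum_{n\in\mathbb Z}\nabla\zeta_n\,\delta(t-n),\qquad \mathbf u=\nabla\psi,\quad x\in\mathbb R^d,$$
where the kicks $\zeta_n$ are independent smooth homogeneous Gaussian fields of finite range. We prove that in every dimension, for all small $\nu>0$, there is exactly one stationary solution with a given mean velocity $b$. It is a function of the past of the force, and it attracts every initial condition with potential $b\cdot x+o(|x|)$.

This establishes, for this model, the one force–one solution principle conjectured by Bakhtin and Khanin. The result holds whenever the mean energy of the flow is smaller than that of the linearised equation. Earlier uniqueness theorems required a compact or effectively compact setting, dimension one, or weak forcing.

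## Abbreviations

- 1F1S: one force–one solution
- a.s.: almost surely
- i.i.d.: independent identically distributed
- TV: total variation

## 1. Introduction

### 1.1. Burgers turbulence in the whole space

The potential of a randomly kicked Burgers flow solves the Hamilton–Jacobi, or Kardar–Parisi–Zhang, equation
$$\partial_t\psi+\tfrac12|\nabla\psi|^2-\nu\Delta\psi=\sum_{n\in\mathbb Z}\zeta_n(x)\,\delta(t-n).\tag{1}$$
A statistical theory of turbulence describes a steady state, so one has to know whether the flow forgets its initial condition. The mean velocity is conserved. The 1F1S principle says that nothing else is remembered: the mean velocity and the past of the force determine the flow.

On the torus this is well understood [Si, EKMS, IK, GIKP]. For the multidimensional equation, Boritchev [Bo] obtains sharp small-scale estimates, uniqueness of the stationary measure and a rate of convergence. His uniqueness argument waits for a long period during which the force is small everywhere. Such periods never occur for a homogeneous force on $\mathbb R^d$, which is the natural setting for homogeneous turbulence.

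### 1.2. State of the art and setting

Bakhtin and Khanin [BK] conjectured that 1F1S holds on $\mathbb R^d$ for all $d$.

- On the line it is known in several models [BCK, Ba, BL, DGR, Li]. The proofs use the order of the line, through non-crossing of paths or $L_1$-contraction. The closest to our setting is the work of Bakhtin and Li [BL] on the viscous kicked equation.
- For $d\ge3$ and weak forcing there are results of Kifer [Ki] and, more recently, [DGRZ, HKN]. In that regime the large scales are diffusive.
- For $d=2,3$ and white-in-time forcing of any strength, Dunlap [Du] proved the existence of stationary solutions by compactness.

To our knowledge, uniqueness in the turbulent regime was open in every dimension $d\geq2$.

We work with the directed polymer associated with (1). The aim is to show that two polymers with the same origin and different remote boundary conditions begin in the same way. The order of the line is replaced by the following observation. By Kahane's inequality [Ka], pairs of paths which seldom meet gain no more from a common environment than from two independent ones. Hence, *if two partition functions are strongly correlated, the two polymers must meet often*. This is a Gaussian analogue of the van den Berg–Kesten inequality [vBK].

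To produce the correlation, we need scales at which the cost of joining two nearby points is comparable to the fluctuations of the free energy. A convexity theorem of Chen [Ch] gives this as soon as the fluctuations grow like a power of time. The lower bounds in [NP, BC] are logarithmic and planar, so we prove the bound we need.

Several ideas come from earlier work. Coarse-grained fractional moments are used as in [CV, La], and the straightness argument follows the scheme of Newman [Ne]. Comparisons of random and non-random fluctuations go back to Alexander [Al]; see also [BSS, ABR], where multiscale arguments exploit a continuous symmetry. The idea that a rare favourable region gains from its many possible positions is inspired by Junk and Lacoin [JL].

The conjecture in [BK] is wider than our theorem. We do not treat $\nu=0$, white-in-time forcing or non-quadratic Hamiltonians, and our convergence is in probability.

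### 1.3. Plan of the paper

Section 2 introduces the polymer, and Section 3 states the results. Sections 4 and 5 contain the upper and the lower estimates for fluctuations. In Section 6 we prove that polymers coalesce, and in Section 7 we deduce the main theorem. The auxiliary proofs are in the appendices.

## 2. Notation and setup

### 2.1. Random setting

The kicks $\zeta_n$ are i.i.d. centred Gaussian fields with $\mathbf E\,\zeta_n(x)\zeta_n(y)=\mathcal R(x-y)$. We assume that
$$\mathcal R\in C_c^\infty(\mathbb R^d),\qquad \mathcal R\ge0,\qquad \mathcal R(0)>0.$$
An example is white noise convolved with a nonnegative bump function. The kicks are a.s. smooth and grow sublinearly.

If the potential equals $\psi^0$ just before time $m$, we denote by $\mathcal S_{m,n}\psi^0$ its value just before time $n$, given by the Cole–Hopf formula. We write $[\psi]=\psi-\psi(0)$ and
$$\mathcal H_b=\{\psi\in C(\mathbb R^d):\ \psi(0)=0,\ \psi(x)=b\cdot x+o(|x|)\}.$$
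This space carries the topology of locally uniform convergence. The maps $[\mathcal S_{m,n}\,\cdot\,]$ define a Markov chain on it.

### 2.2. Polymers

Let $g_n$ be the centred Gaussian density with covariance $n\,\mathrm{Id}$, and $g=g_1$. Put
$$\beta=\frac{\sqrt{\mathcal R(0)}}{2\nu},\qquad V_k(x)=-\frac{\zeta_{-k}(\sqrt{2\nu}\,x)}{\sqrt{\mathcal R(0)}},\qquad B_k(x)=e^{-\psi(-k-0,\sqrt{2\nu}\,x)/2\nu}.$$
The covariance $R$ of $V_k$ satisfies $0\le R\le R(0)=1$ and vanishes outside a ball of radius $r_0$. Equation (1) becomes
$$B_{k-1}=g*(e^{\beta V_k}B_k).\tag{2}$$

A *boundary condition at time $n$* is a positive continuous function $B_n$, independent of $V_1,\dots,V_n$ up to a constant factor, for which $B_0(0)<\infty$. It defines the *polymer measure* $\mu$ on paths with $X_0=0$, with density
$$B_0(0)^{-1}\prod_{k=1}^n g(X_k-X_{k-1})e^{\beta V_k(X_k)}\;B_n(X_n).$$
Under $\mu$ the path is a Markov chain. We write $\langle\cdot\rangle$ for the average over $\mu$, $\rho_k$ for the density of $X_k$, and $\mathbf P,\mathbf E$ for the joint law of the kicks and the path. The polymer is *free* if $B_n=1$, and then we put $F_n=\log B_0(0)$.

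Let $Z_{m,n}(x,y)$ be the kernel which maps $B_n$ to $B_m$, and $A_n=Z_{0,n}(0,\cdot)$. The law of the kicks is invariant under $V_k\mapsto V_k(\cdot+x_k)$ for any deterministic sequence $(x_k)$. By this *shear invariance*, $Z_{m,n}(x,y)/g_{n-m}(y-x)$ is a stationary field in $(x,y)\in\mathbb R^{2d}$.

The Chapman–Kolmogorov equation and Jensen's inequality show that $\mathbf E\log(A_n(0)/g_n(0))$ is superadditive. Denote its growth rate by $\lambda\in[0,\beta^2/2]$, and put
$$W_{m,n}(x,y)=\frac{e^{-\lambda(n-m)}Z_{m,n}(x,y)}{g_{n-m}(y-x)},\qquad W_n=W_{0,n}(0,0),\qquad e(n)=-\mathbf E\log W_n\in[0,\lambda n].$$
In the same way, $\log\mathbf EW_n^p$ is superadditive for $0<p\le1$. Thus
$$f(p):=\lim_n\tfrac1n\log\mathbf EW_n^p\ge0,\qquad \mathbf EW_n^p\le e^{nf(p)}.$$

### 2.3. Preliminaries

**Lemma 2.1** (Kahane [Ka]). *Let $G,G'$ be continuous centred Gaussian fields on a Euclidean space, with covariances $K\ge K'$ pointwise. For any measure $\mathfrak m$ and $0<q\le1$,*
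$$\mathbf E\Big(\int e^{G-\mathbf EG^2/2}\,d\mathfrak m\Big)^q\le\mathbf E\Big(\int e^{G'-\mathbf EG'^2/2}\,d\mathfrak m\Big)^q.$$

**Lemma 2.2** (Chen [Ch]). *If $F$ is a convex Lipschitz function of a standard Gaussian vector, then $\Phi(p)=p^{-1}\log\mathbf Ee^{pF}$, with $\Phi(0)=\mathbf EF$, is convex on $\mathbb R$.*

*Proof.* Let $\mathsf W$ be a Brownian motion. For $p>0$, the variational formula of [BD] gives
$$\Phi(p)=\sup_v\mathbf E\Big[F\Big(\mathsf W_1+p\!\int_0^1\! v\Big)-\frac p2\!\int_0^1\!|v|^2\Big],\qquad \Phi(-p)=\inf_v\mathbf E\Big[F\Big(\mathsf W_1+\!\int_0^1\! v\Big)+\frac1{2p}\!\int_0^1\!|v|^2\Big],$$
with $v$ adapted. The first functional is convex in $p$, and the second is jointly convex in $(v,p)$. Finally, $\Phi$ is smooth at $0$. ∎

Conditioning on finitely many Gaussian coordinates and passing to the limit, we see that $\Phi_n(p)=p^{-1}\log\mathbf EW_n^p$ is convex, with $\Phi_n(0)=-e(n)$. This has two consequences on $(0,1]$:
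$$f(p)/p^2\ \text{ is nondecreasing},\qquad \log\mathbf EW_n^{-p}\le2p\,e(n)+nf(p).\tag{3}$$

We write $\dot X_k=X_k-X_{k-1}$, $\ddot X_k=\dot X_{k+1}-\dot X_k$ and $V_k^*=\sup_{|x-X_k|\le r_0+1}|V_k(x)|$.

**Lemma 2.3.** *For any boundary condition at time $n$ and $1\le k<n$,*
$$\mathbf Ee^{c|\ddot X_k|^2}+\mathbf Ee^{c(V_k^*)^2}+\mathbf E\int\rho_k^2\le C.$$
*For the free polymer, the last two bounds also hold for $k=n$.*

*Proof.* Let $\mathbf P^k$ be the joint law obtained by omitting the factor $e^{\beta V_k}$ from the polymer measure, and $\rho_k^0$ the corresponding density of $X_k$. Under $\mathbf P^k$, the kick $V_k$ is independent of the path. Given its neighbours, $X_k$ is Gaussian with fixed variance and is centred at their midpoint (at $X_{n-1}$ if $k=n$). In particular, $\rho_k^0\le C$.

We have $d\mathbf P/d\mathbf P^k=e^{\beta V_k(X_k)}/\int e^{\beta V_k}\rho_k^0$. By Jensen's inequality, this density has second moment at most $e^{8\beta^2}$. The claims follow by the Cauchy–Schwarz inequality. ∎

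We will also use the following consequence of Jensen's inequality:
$$\log\phi+|x|^2\ \text{convex}\quad\Longrightarrow\quad\phi(x)\le C\int_{|y-x|\le1}\phi(y)\,dy.\tag{4}$$

### 2.4. Agreements

Constants $c,C$ are positive and nonrandom. They may depend on $d$, $\mathcal R$, $\nu$ and the exponent $\alpha$ of Definition 4.1. They never depend on time or on boundary conditions. We use the inequality $(\sum x_i)^p\le\sum x_i^p$, $0<p\le1$, without comment.

## 3. Main results

Let
$$\mathcal E(\nu)=-\lim_{n\to\infty}n^{-1}\,\mathbf E\,(\mathcal S_{0,n}0)(0).$$
By Corollary 4.4 the limit exists and equals $2\nu\lambda$. Averaging (1) shows that it is the long-time mean of the energy $\frac12|\mathbf u|^2$. It never exceeds $\mathcal R(0)/4\nu$, which is the mean energy for the linearised equation. We say that the *coupling is strong* if
$$\mathcal E(\nu)<\mathcal R(0)/4\nu,\qquad\text{that is,}\qquad\lambda<\beta^2/2.\tag{5}$$

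**Proposition 3.1.** *The energy $\mathcal E(\nu)$ is bounded uniformly in $\nu\le1/2$. Hence (5) holds for all $\nu\le\nu_0(d,\mathcal R)$.*

The proof is in Appendix 1. In polymer language, (5) is very strong disorder. For lattice polymers the analogous condition holds at all temperatures if $d\le2$ [CV, La], and fails only in weak disorder [JL]. We do not use these facts.

**Theorem 3.2.** *Let $d\ge1$, assume (5) and fix $b\in\mathbb R^d$. There exist $\mathcal H_b$-valued random variables $\Psi_n^b$, $n\in\mathbb Z$, with the following properties.*

*(i) A.s., $\Psi_n^b=[\mathcal S_{m,n}\Psi_m^b]$ for all $m<n$. Each $\Psi_n^b$ is a measurable function of $(\zeta_k)_{k<n}$. The velocity $\nabla\Psi_n^b(x)$ is stationary in $(n,x)$, has mean $b$ and has finite moments of all orders.*

*(ii) For every $\psi^0\in\mathcal H_b$ and every $n$,*
$$[\mathcal S_{m,n}\psi^0]\longrightarrow\Psi_n^b\quad\text{as }m\to-\infty,$$
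*locally uniformly, in probability. The velocities converge in the same sense.*

*(iii) Let $(\psi_n)_{n\in\mathbb Z}$ be an $\mathcal H_b$-valued solution such that $\psi_n$ is independent of $(\zeta_k)_{k\ge n}$ and its law does not depend on $n$. Then $\psi_n=\Psi_n^b$ a.s.*

**Corollary 3.3.** *Assume (5). The law $\mathcal M_b$ of $\Psi_0^b$ is the only stationary measure on $\mathcal H_b$. Any two solutions with initial conditions in $\mathcal H_b$ converge in law to $\mathcal M_b$, and their difference, modulo constants, tends to $0$ locally uniformly in probability.*

*Every stationary measure whose velocity is homogeneous and ergodic in space, with a finite moment of some order $r>d$, is one of the $\mathcal M_b$.*

## 4. Upper estimates

This section does not use (5).

**Definition 4.1.** Let $0<\alpha\le1/2$. An *$\alpha$-gauge* is a function $s:[1,\infty)\to[1,\infty)$ such that for all $r,n\ge1$,
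$$r^\alpha\le s(rn)/s(n)\le r^{1/2},\qquad nf(1/s(n))\le1.$$
The associated *width* is $w(n)=\sqrt{ns(n)}$.

By (3), $s(n)=(1+\beta)\sqrt n$ is always a gauge. Our constants depend on a gauge only through $\alpha$.

For $0<p\le1$, put
$$\mathcal A_n(p,w)=\sup_{\mathfrak m}\mathbf E\Big(\int W_{0,n}\,d\mathfrak m\Big)^p,$$
where $\mathfrak m$ ranges over probability measures supported by a product of two cubes of side $w$.

**Lemma 4.2.** *For $1\le m\le n$ and $w^2\ge m$,*
$$\mathcal A_n(p,w)\le C\exp\big(2p\,e(m)+Cpw^2/m\big)\,\mathbf EW_{n+2m}^p,\tag{6}$$
$$e^{nf(p)}\le C\big(1+\sqrt{n/p}\,/w\big)^d\,\mathcal A_n(p,w).\tag{7}$$

*Proof.* By stationarity we may centre both cubes at $0$. By stationarity and concavity, convolving $\mathfrak m$ with the uniform measure on their product can only increase the expectation. So, at the price of a constant factor, we may replace $\mathfrak m$ by the uniform measure $\mathfrak u$ on the doubled cubes.

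Consider a Gaussian bridge of length $n+2m$ from $0$ to $0$. The law of its positions at times $m$ and $m+n$ dominates $ce^{-Cw^2/m}\mathfrak u$. Hence
$$W_{n+2m}\ge ce^{-Cw^2/m}\int W_{0,m}(0,x)\,W_{m,m+n}(x,y)\,W_{m+n,n+2m}(y,0)\,d\mathfrak u.$$
Condition on the middle factor. By Jensen's inequality, the outer factors reduce the $p$-th moment by a factor no smaller than $e^{-2pe(m)}$. This proves (6).

For (7), Jensen's inequality gives $\mathbf EW_{kn}^p\le\mathbf Ee^{p(F_{kn}-\lambda kn)}$. Split the free partition function according to the cubes visited at times $n,2n,\dots,kn$, and integrate out the $k$ blocks of kicks one at a time. A sequence of cubes contributes at most $\mathcal A_n(p,w)^k$ times the $p$-th power of its probability for the Gaussian walk. These powers add up to at most $\big(C(1+\sqrt{n/p}/w)^d\big)^k$. Let $k\to\infty$. ∎

**Theorem 4.3.** *For any gauge, $e(n)\le Cs(n)$.*

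*Proof.* Fix $K_0\ge3$ with $4K_0^{-\alpha}\le1/2$. For $n<K_0$ we use $e(n)\le\lambda n$.

Otherwise put $m=\lfloor n/K_0\rfloor$, $p=1/(2s(n))$ and $w=w(m)$. Apply (6) and (7) with $n-2m$ in place of $n$. Since $f\ge0$, we get
$$\Phi_n(p)\ge-2e(m)-Cs(n).$$
Also $\Phi_n(2p)\le s(n)$ by the definition of a gauge. By convexity, $\Phi_n(0)\ge2\Phi_n(p)-\Phi_n(2p)$, so
$$e(n)\le4e(m)+Cs(n).$$
Since $4s(m)\le s(n)/2$, the claim follows by induction. ∎

**Corollary 4.4.** *Let $p=1/s(n)$ and $n\le n'\le4n$. Then $\mathcal A_{n'}(p,w(n))\le C$, and $\mathbf E(\int W_{0,n'}\,d\mathfrak m)^{-p}\le C$ for every probability measure $\mathfrak m$. Moreover, $\mathbf E|F_n-\lambda n|\le Cs(n)$.*

*Proof.* The first bound is (6) with $m=n$. The second follows from Jensen's inequality and (3). Summing over the cubes which contain $X_n$, we get $\mathbf Ee^{\pm p(F_n-\lambda n)}\le C$, which gives the third. ∎

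Given a boundary condition $B_n$, tile $\mathbb R^d$ by cubes $U$ of side $w(n)$, with $U_0$ centred at $0$. Put
$$h_U=\int_Ug_nB_n,\qquad\mathcal Z_U=\int_UW_{0,n}(0,y)g_n(y)B_n(y)\,dy,\qquad\mathcal Z=\sum_U\mathcal Z_U.$$
Then $\mu(X_n\in U)=\mathcal Z_U/\mathcal Z$, and Corollary 4.4 gives
$$\mathbf E(\mathcal Z_U/h_U)^{\pm1/s(n)}\le C.\tag{8}$$

A sequence of deterministic boundary conditions $B^L$ at times $L\to\infty$ is called *sublinear* if $\sup_y|\log B^L(y)|/(|y|+L)\to0$. Denote the corresponding polymer measures by $\mu^L$.

**Lemma 4.5.** *For a sublinear sequence, any gauge and $n,A\ge1$,*
$$\limsup_{L\to\infty}\mathbf E\,\mu^L\big(|X_n|>Aw(n)\big)^{1/s(n)}\le Ce^{-cA^2}.\tag{9}$$

*Proof. Step 1: the endpoint.* Fix $v>0$ and use the gauge $(1+\beta)\sqrt n$ at time $L$, with $p=1/s(L)$. By (8) and the Cauchy–Schwarz inequality,
$$\mathbf E\,\mu^L(X_L\in U)^{p/2}\le C(h_U/h_{U_0})^{p/2}.$$
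If $U$ meets $\{|y|>vL\}$ and $L$ is large, then $h_U/h_{U_0}\le e^{-\operatorname{dist}(0,U)^2/8L}$. Summing over $U$, we find that $\mu^L(|X_L|>vL)\to0$ in probability.

*Step 2: one scale.* Return to the given gauge and put $p=1/s(n)$, $w=w(n)$. Let $2n\le n'\le4n$ and let $U$ be a cube of side $w$. For any boundary condition at time $n'$ and $x\ge0$, we claim that
$$\mathbf E\,\mu\big(X_{n'}\in U,\ |X_n-\tfrac n{n'}X_{n'}|\ge xw\big)^{p}\le Ce^{-cx^2}.\tag{10}$$
Let $\mathfrak m$ be the probability measure proportional to $g_{n'}B_{n'}1_U$. The probability in (10) is at most a ratio with denominator $\int W_{0,n'}(0,y)\,\mathfrak m(dy)$ and numerator
$$\int\mathfrak m(dy)\int_{|z-ny/n'|\ge xw}W_{0,n}(0,z)W_{n,n'}(z,y)\,\mathfrak b_y(dz).$$
Here $\mathfrak b_y$ is the law at time $n$ of the Gaussian bridge to $y$.

Split the numerator according to the cube containing $z$ and apply Corollary 4.4 to each of the two blocks. Since $pw^2/n=1$, its $p$-th moment is at most $Ce^{-cx^2}$. The denominator has a bounded moment of order $-p$. So the ratio has a moment of order $p/2$ at most $Ce^{-cx^2}$. This implies (10), because a probability is at most $1$.

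*Step 3: all scales.* Let $n_j=2^jn$ for $j<J$ and $n_J=L\in[2n_{J-1},4n_{J-1})$. Put $v_j=\frac{Aw}{2n}(1+2^{-j/8})$. If $|X_n|>Aw$ and $|X_L|\le AwL/2n$, then for some $j<J$,
$$|X_{n_j}|>v_jn_j,\qquad|X_{n_{j+1}}|\le v_{j+1}n_{j+1}.$$
Since $w\le w(n_j)\le2^{3j/4}w$, the deviation in (10) at scale $n_j$ is then at least $cA2^{j/8}w(n_j)$. Also $X_{n_{j+1}}$ lies in one of $(C2^jA)^d$ cubes of side $w(n_j)$.

As $1/s(n_j)\le p$, these events contribute at most
$$\sum_j(C2^jA)^de^{-cA^22^{j/4}}\le Ce^{-cA^2}.$$
The event $|X_L|>AwL/2n$ is covered by Step 1. ∎

## 5. Lower estimates

From now on we assume (5).

**Theorem 5.1.** *There exists $\chi>0$ such that $\mathbf E|F_T-\lambda T|\ge T^\chi$ for all large $T$ of the form $10^N$.*

Only the following consequence is used later.

**Corollary 5.2.** *There exist $\kappa>2$ and a sequence of numbers $q\to0$ such that $f(q)\ge q^\kappa$ and*
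$$f(p)\le f(q)(p/q)^\kappa,\qquad q\le p\le1.\tag{11}$$
*For each such $q$, the function*
$$s(n)=q^{-1}\max\{(nf(q))^{1/\kappa},(nf(q))^{1/2}\}\tag{12}$$
*is a $1/\kappa$-gauge.*

*Proof.* Take $\kappa>\max(2,1/\chi)$. If $f(p)p^{-\kappa}$ were bounded, then $Cn^{1/\kappa}$ would be a gauge, and Corollary 4.4 would contradict Theorem 5.1. So we may take for $q$ the maximum points of $f(p)p^{-\kappa}$ on $[\varepsilon,1]$ as $\varepsilon\to0$.

The inequality $nf(1/s(n))\le1$ follows from (11) if $nf(q)\le1$, and from (3) otherwise. The other properties of a gauge are immediate. ∎

To prove Theorem 5.1, we raise the kicks along the path at polynomially many times, while changing their law by a bounded amount. The cost stays bounded because the times are chosen at random.

### 5.1. Raising the kicks along the path

Fix $T=10^N$ and consider the free polymer of length $T$. Put $F=F_T$ and
$$a_k=\int R(x-X_k)\rho_k(x)\,dx\in[0,1].$$

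**Lemma 5.3.** *There exists $\bar a>0$ such that $\sum_{k\le T}\mathbf Ea_k\ge\bar aT$ for large $T$. Moreover, $\sum_{k\le T}\mathbf E|\dot X_k|^2\le CT$.*

The proof is in Appendix 1.

Let $Y_t=(V_k,X_k)_{k\le t}$ and $Y_\infty=Y_T$. For $S\subset[1,t]$, let $\Theta_S$ be the bijection which keeps the path and replaces $V_k$ by $V_k+R(\cdot-X_k)$ for $k\in S$. Denote by $A_t^S$ the function $A_t$ computed with the modified kicks. Put
$$D_t(S)=\log\frac{A_t^S(X_t)}{A_t(X_t)},\qquad D_\infty(S)=F\circ\Theta_S-F,$$
$$\Lambda_t(S)=\sum_{k\in S}\big(V_k(X_k)+\tfrac12-\beta\big)+D_t(S).$$
By Jensen's inequality,
$$\beta|S|\ge D_\infty(S)\ge\beta G(S),\qquad G(S):=\sum_{k\in S}a_k.\tag{13}$$

Let $\pi_t=\mathbf E[\rho_t\mid V_1,\dots,V_t]$, $J_t=-\log\pi_t(X_t)$ and $J_\infty=0$. Write the law of $Y_t$ as $e^{-J_t}m_t$. With respect to the product of the laws of the kicks and of the Gaussian walk, $m_t$ has density $e^{\beta\sum_{k\le t}V_k(X_k)}/A_t(X_t)$. For $t=\infty$ the denominator is $e^F$. The Cameron–Martin formula, applied for a fixed path, gives
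$$\int\phi\circ\Theta_S\;e^{-\Lambda_t(S)}\,dm_t=\int\phi\,dm_t.\tag{14}$$

Comparing $\pi_t$ with a density proportional to $(1+|x|)^{-d-1}$ and using Lemma 5.3, we get $\mathbf EJ_t\le C\log T$. By Lemma 2.3, $\mathbf Ee^{-J_t}=\mathbf E\int\pi_t^2\le C$. Therefore
$$\frac1T\sum_{t\le T}\mathbf EJ_t-\mathbf E\min_{t\le T}J_t\le C_2N.\tag{15}$$

The next lemma says that $D$ is almost subadditive. It is proved in Appendix 2.

**Lemma 5.4.** *Let $I\subset[2,T]$ have at most $2\cdot10^l$ elements. Let $\tau\in[\max I+2,T]$ be a random time such that $\{\tau\ge k\}$ is determined by the kicks and $X_k,\dots,X_T$. Let $t\ge\tau$ be deterministic, possibly $\infty$.*

*Suppose that either $S'=\emptyset$, or $\tau$ is deterministic and $S'\subset(\tau,t]$ is sampled from a law depending only on the kicks and $X_\tau,\dots,X_T$. If $S\subset I$ satisfies $\mathbf P(k\in S\mid Y_T,S')\le5^{-l}$ for all $k$, then*
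$$\mathbf E\big(D_t(S\cup S')-D_t(S')-D_\tau(S)\big)^+\le C_1.$$

### 5.2. Moves

A *window of level $l$* is a set of integers $I=(t',t'']$, where $t''=t'+10^l\le T$ and $10^l$ divides $t'$.

A *move* on $I$ is a pair of probability kernels $\mathsf p(S\mid Y_{t''})$, $\mathsf q(S\mid Y_{t''})$ on nonempty subsets of $I$, which depend on the path only through $X_{t'},\dots,X_{t''}$. We sample $S$ from $\mathsf p$ and apply $\Theta_S$. The kernel $\mathsf q$ is a guess of $S$ from the result.

The *cost* of the move at time $t\ge t''$ is
$$\mathsf c_t=\Lambda_t(S)+\log\mathsf p(S\mid Y_{t''})-\log\mathsf q(S\mid\Theta_SY_{t''}).$$
Summing (14) over $S$, we get for $\phi\ge0$
$$\mathbf E\,e^{-\mathsf c_\infty}\phi(\Theta_SY_T)\le\mathbf E\,\phi(Y_T).\tag{16}$$
In particular, $\mathbf E\mathsf c_\infty\ge0$ and $\mathbf E\mathsf c_\infty^-\le1$.

Let $a(I)$ be the average of $\mathbf Ea_k$ over $I$. A move on a window of level $l$ is *regular* if
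$$\mathbf P(k\in S\mid Y_T)\le5^{-l}\ \text{ for all }k,\qquad\mathbf E\min(1,G(S))\ge a(I),\qquad\mathbf E\mathsf c_\infty<\infty.$$

### 5.3. Proof of Theorem 5.1

Fix the constants
$$\varepsilon=\frac{\bar a}{112},\quad\eta=\frac{\varepsilon^2}{100},\quad\delta_0=\frac{8C_2}{\bar a},\quad r=\frac{10\delta_0}{\varepsilon},\quad K=6r+2+\frac{3C_1}{\varepsilon},\quad\varkappa=\frac{\bar a}{320K}.$$
Put $\sigma=2(1+e^{2K})(\beta\varepsilon)^{-1}\mathbf E|F-\lambda T|$. If $G(S)\ge\sigma$, then by (13) either $F$ or $F\circ\Theta_S$ is at distance at least $\beta\sigma/2$ from $\lambda T$. So by (16) and Markov's inequality, every move satisfies
$$\mathbf P\big(\mathsf c_\infty\le2K,\ G(S)\ge\sigma\big)\le\varepsilon.\tag{17}$$
Define the *value* of a move as
$$\mathbf E\log\big(1+\min(G(S),\sigma)\big)-\varkappa\,\mathbf E\mathsf c_\infty.$$
It is at most $\log(1+\sigma)$.

A window $I$ of level $l\ge1$ consists of ten windows $I_1,\dots,I_{10}$ of level $l-1$, with right endpoints $t_1<\dots<t_{10}$. Put
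$$\mathsf m_j=\min_{t\in I_j}J_t,\qquad\delta(I)=\frac1{10}\sum_j\mathbf E\,\mathsf m_j-\mathbf E\min_j\mathsf m_j\ge0.$$
Call $I$ *good* if $\delta(I)\le\delta_0$ and $a(I_2)\ge\bar a/2$.

**Claim.** *Given regular moves on $I_1,\dots,I_{10}$, there is a regular move on $I$ whose value is at least the average of their values. If $I$ is good, the value exceeds this average by at least $\varkappa\eta$.*

We first deduce the theorem. Choose a level uniformly in $\{1,\dots,N\}$, and then a window of this level uniformly.

By telescoping and (15), the mean of $\delta(I)$ is at most $C_2$. The mean of $a(I_2)$ is at least $\bar a-3/\sqrt N$. Indeed, for a uniformly chosen time, the fraction of levels at which it lies in the second subwindow has mean $1/10$ and standard deviation $3/(10\sqrt N)$. Hence, for large $N$, the chosen window is good with probability at least $\bar a/8$.

At level $0$ the only move is regular, and its value is at least $-C$ by Lemma 2.3 and (13). Iterating the Claim gives
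$$\log(1+\sigma)\ge\varkappa\eta\bar aN/8-C,$$
which proves the theorem.

We now prove the Claim. Denote the given moves by $(\mathsf p_j,\mathsf q_j)$ and their costs by $\mathsf c_t^j$. Sample the sets $S_j$ independently given $Y_T$.

*Step 1: mixing.* Choose $j$ uniformly and take $S=S_j$. With the guess $\bar{\mathsf q}=\frac1{10}\sum\mathsf q_j$, this is a regular move whose value is the average value.

Now replace $\bar{\mathsf q}$ by the conditional law $\mathsf q^*$ of $S$ given $\Theta_SY_{t_{10}}$. By the Markov property, $\mathsf q^*$ does not depend on the path before the window. The mean cost decreases by the relative entropy $\Delta=\mathbf E\log(\mathsf q^*/\bar{\mathsf q})\ge0$.

It remains to treat good windows with $\Delta<\eta$. Let $Q_j$ be the law of $(S_j,\Theta_{S_j}Y_{t_{10}})$, and $\bar Q$ the law of $\Theta_SY_{t_{10}}$. Since $S$ determines $j$, Pinsker's inequality gives
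$$\sum_j\|Q_j-\mathsf q_j\otimes\bar Q\|_{TV}\le\varepsilon.$$
The tenth move does not change $Y_{t_9}$. Hence, for $j\in\{2,6\}$,
$$\big\|\operatorname{Law}(S_j,\Theta_{S_j}Y_{t_9})-\mathsf q_j\otimes\operatorname{Law}(Y_{t_9})\big\|_{TV}\le\varepsilon.\tag{18}$$

*Step 2: a move which cannot be located is cheap.* Fix $j\in\{2,6\}$, and mark with a prime the quantities evaluated after applying $\Theta_{S_j}$.

The oscillation of $\mathsf m_1,\dots,\mathsf m_9$ has mean at most $10\delta_0$, so it exceeds $r$ with probability at most $\varepsilon$. By (18), the oscillation of $\mathsf m_1',\dots,\mathsf m_9'$ exceeds $r$ with probability at most $2\varepsilon$. Also $\mathsf m_1'=\mathsf m_1$.

Restrict the two measures in (18) to the data up to time $t\in[t_j,t_9]$. By (14), the density of the second with respect to the first is $\exp(-\mathsf c_t^j+J_t-J_t')$. Stopping at the first time when this density is below $e^{-1}$, we see from (18) that such a time exists with probability at most $\varepsilon/(1-e^{-1})\le2\varepsilon$.

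Let $\tau$ be the last $t\in I_{j+2}$ with $J_t\le\mathsf m_{j+3}+r$, or $\min I_{j+2}$ if there is none. Outside an event of probability $5\varepsilon$,
$$\mathsf c_\tau^j\le J_\tau-J_\tau'+1\le(\mathsf m_1+2r)-(\mathsf m_1-r)+1=3r+1.$$
Lemma 5.4 applies to this $\tau$, with $S'=\emptyset$. It gives
$$\mathbf P\big(\mathsf c^j_{t_{j+3}}>3r+1+C_1/\varepsilon\big)\le6\varepsilon.\tag{19}$$

*Step 3: doubling.* Consider the move $\tilde S=S_2\cup S_6$ with the guess
$$\tilde{\mathsf q}(S_2\cup S_6\mid y)=\mathsf q_2(S_2\mid y)\,\mathsf q_6(S_6\mid\Theta_{S_2}^{-1}y).$$
Its cost satisfies
$$\tilde{\mathsf c}_{t_9}=\mathsf c^2_{t_5}+\mathsf c^6_{t_9}+D_{t_9}(\tilde S)-D_{t_9}(S_6)-D_{t_5}(S_2).$$
By (19) and Lemma 5.4, $\mathbf P(\tilde{\mathsf c}_{t_9}>K)\le13\varepsilon$. The same lemma gives $\mathbf E(\tilde{\mathsf c}_\infty-\tilde{\mathsf c}_{t_9})^+\le C_1$, so $\mathbf P(\tilde{\mathsf c}_\infty>2K)\le14\varepsilon$. Using (17), we obtain
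$$\mathbf P\big(\tilde{\mathsf c}_{t_9}\le K,\ G(\tilde S)<\sigma\big)\ge1-28\varepsilon.\tag{20}$$

Define a move on $I$ as follows. Choose $j$ uniformly. If $j\in\{2,6\}$ and $\tilde{\mathsf c}_{t_9}\le K$, take $S=\tilde S$; otherwise take $S=S_j$. Use the guess $(\bar{\mathsf q}+\tilde{\mathsf q})/2$.

The cost is at most $\tilde{\mathsf c}_\infty$ in the first case and at most $\mathsf c^j_\infty+\log2$ in the second. So the mean cost exceeds the average one by at most $K+C_1+1+\log2\le2K$. The move is regular, since $S\supset S_j$ and each $S_i$ is used for at most two values of $j$.

For $x,y\ge0$ we have
$$\log(1+x+y)-\tfrac12\log(1+x)-\tfrac12\log(1+y)\ge\tfrac14\min(1,x).$$
By (20), the first term of the value therefore increases by at least $\frac1{20}(a(I_2)-28\varepsilon)\ge\bar a/80$. The net gain is at least $\bar a/80-2K\varkappa=\bar a/160\ge\varkappa\eta$. ∎

## 6. Coalescence of polymers

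For two paths of length $n$, define the *overlap* $O=\sum_{k\le n}R(X_k-X_k')$. For two polymer measures in the same kicks, put $\Pi(u)=\mu\otimes\mu'(O\le u)$.

**Lemma 6.1.** *Let $n\to\infty$ and $u\ge n^c$. Then*
$$\big(\|\rho_1-\rho_1'\|_{TV}-\Pi(u)\big)^+\longrightarrow0$$
*in probability, uniformly in the boundary conditions.*

*Proof.* Sample $(X,X')$ from $\mu\otimes\mu'$ and put $\delta_k=X_k-X_k'$. Condition on the kicks, on the unordered pairs $\{X_k,X_k'\}$ for $k<n$, and on $(X_n,X_n')$.

What remains random is the sign of each $\delta_k$, $k<n$, with weights $\exp(\frac12\sum_k\delta_k\cdot\delta_{k+1})$. This is an Ising chain. The signs of the products $\delta_k\cdot\delta_{k+1}$ are independent, and each is negative with probability at most $e^{-|\delta_k\cdot\delta_{k+1}|}$. Put
$$\Sigma=\sum_{k=1}^{n-1}e^{-|\delta_k\cdot\delta_{k+1}|}.$$
The conditional bias of the sign at time $1$ is $\prod_k\tanh(|\delta_k\cdot\delta_{k+1}|/2)\le e^{-\Sigma}$. Hence, for any $\Sigma_0>0$,
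$$\|\rho_1-\rho_1'\|_{TV}\le e^{-\Sigma_0}+\Pi(u)+\mu\otimes\mu'(\Sigma\le\Sigma_0,\ O>u).$$
It suffices to show that the mean of the last term tends to $0$.

Let $\mathcal N$ be the number of negative products. Then $\mathbf E[\mathcal N;\Sigma\le\Sigma_0]\le\Sigma_0$. By Lemma 2.3, with probability tending to $1$, all $|\ddot X_k|$ and $|\ddot X_k'|$ are at most $C\sqrt{\log n}$. On this event, suppose that $1<k<n$, that $|\delta_k|\le r_0$, and that both products containing $\delta_k$ are nonnegative. Then
$$0\le\delta_k\cdot\delta_{k+1}\le\delta_k\cdot(\delta_{k-1}+\delta_{k+1})\le C\sqrt{\log n}.$$
Consequently $O\le2+2\mathcal N+\Sigma\,e^{C\sqrt{\log n}}$, and the claim follows. ∎

**Theorem 6.2.** *Let $(B_k)_{k\ge0}$ and $(B_k')_{k\ge0}$ be random positive continuous solutions of (2). Let $\mathcal F^n$ be generated by $V_k$, $k>n$, and by $B_k/B_k(0)$ and $B_k'/B_k'(0)$, $k\ge n$.*

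*Assume that $\mathcal F^n$ is independent of $V_1,\dots,V_n$ for every $n$, and that both polymer measures satisfy the bound in (9) for every gauge. Then $B$ and $B'$ are a.s. proportional.*

*Proof.* Fix large constants $M$ and $Q$; we will choose $Q$ depending on $M$. Take a small $q$ from Corollary 5.2, with the gauge (12). Put
$$m=\lceil Q^2/f(q)\rceil,\qquad n=10m,\qquad p=1/s(n),\qquad w=w(n).$$
Then $Q^2\le mf(q)\le2Q^2$ and $3Q\le q/p\le5Q$. Constants $C_M$ may depend on $M$, but not on $Q$ or $q$. We use the notation of (8) at time $n$.

*Step 1: the boundary conditions are localised.* We have $\sum_Uh_U^p=\mathcal Z^p\,\Xi$, where
$$\Xi=\sum_U\mu(X_n\in U)^p(h_U/\mathcal Z_U)^p.$$
By (8), (9) and the Cauchy–Schwarz inequality, $\mathbf E\,\Xi^{1/2}\le C$.

Call a cube *near* if it meets the ball of radius $Mw$. With probability at least $1-C/\sqrt M$, we have $\Xi\le M$, $\mu(|X_n|\le Mw)\ge1/2$, and $\mathcal Z_U^p\le M^{d+1}h_U^p$ for all near cubes. In that case there is a near cube $U^*$ with
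$$\sum_Uh_U^p\le CM^{2d+2}\,h_{U^*}^p.\tag{21}$$
Let $\mathcal G\in\mathcal F^n$ be the event that such a cube exists both for $B$ and for $B'$. Then $\mathbf P(\mathcal G)\ge1-C/\sqrt M$.

In Steps 2 and 3 we condition on $\mathcal F^n$ and work on $\mathcal G$. We normalise each boundary condition so that $h_{U^*}=1$.

*Step 2: the partition functions are correlated.* For $q'\in\{q,4q\}$, (21) gives $\sum_Uh_U^{q'}\le e^{C_MQ}$. By (6) and Theorem 4.3,
$$\mathbf E\mathcal Z^{q'}\le\exp\big(12mf(q')+C_MQ\big),\tag{22}$$
and similarly for $\mathcal Z'$.

For a lower bound, keep only the paths with $X_{9m}\in U_0$ and $X_n\in U^*$. For $y\in U^*$, the Gaussian bridge to $y$ has density at least $w^{-d}e^{-C_Ms(n)}$ on $U_0$ at time $9m$. Thus
$$\mathcal Z\ge e^{-C_Ms(n)}\int W_{0,9m}(0,z)\,\Gamma(z)\,\mathfrak u(dz),\qquad\Gamma(z)=\int_{U^*}W_{9m,n}(z,y)g_n(y)B_n(y)\,dy,$$
where $\mathfrak u$ is uniform on $U_0$. The field $\Gamma$ is independent of $W_{0,9m}$, and $\mathbf E\log\Gamma(z)\ge-e(m)$. The same holds for $\mathcal Z'$ with a field $\Gamma'$.

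By the Cauchy–Schwarz and Jensen inequalities,
$$\mathbf E(\mathcal Z\mathcal Z')^q\ge e^{-C_MQ}\,\mathbf E\Big(\int W_{0,9m}(0,z)\sqrt{\Gamma\Gamma'}\,d\mathfrak u\Big)^{2q}\ge e^{-C_MQ}\,\mathbf EW_{9m}^{2q}.$$
Applying (6) and (7) with $7m$ in place of $n$, we get
$$\mathbf E(\mathcal Z\mathcal Z')^q\ge\exp\big(7mf(2q)-C_MQ\big).\tag{23}$$
By (3), $f(2q)\ge4f(q)$. So (22) and (23) yield
$$\frac{\mathbf E(\mathcal Z\mathcal Z')^q}{\mathbf E\mathcal Z^q\,\mathbf E\mathcal Z'^q}\ge e^{4Q^2-C_MQ}.\tag{24}$$
Fix $Q$ so that the right-hand side is at least $4e^{\beta^2}$.

*Step 3: correlation forces overlap.* Consider two Gaussian fields indexed by pairs of paths:
$$\beta\sum_{k\le n}\big(V_k(X_k)+V_k(X_k')\big),\qquad\beta\sum_{k\le n}\big(V_k(X_k)+\tilde V_k(X_k')\big),$$
where $\tilde V$ is an independent copy of $V$. Since $R\ge0$, the covariance of the first dominates that of the second. Their variances differ by $2\beta^2O$.

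Apply Lemma 2.1 on the set $\{O\le1/q\}$. With $\Pi=\Pi(1/q)$, we obtain
$$\mathbf E(\mathcal Z\mathcal Z'\,\Pi)^q\le e^{\beta^2}\,\mathbf E\mathcal Z^q\,\mathbf E\mathcal Z'^q\le\tfrac14\,\mathbf E(\mathcal Z\mathcal Z')^q.$$
Thus the event $\{\Pi^q\le1/2\}$ carries at least half of $\mathbf E(\mathcal Z\mathcal Z')^q$.

By (11), $mf(4q)\le2\cdot4^\kappa Q^2$. So (22) bounds $\mathbf E(\mathcal Z\mathcal Z')^{2q}$ from above, and (23) bounds $\mathbf E(\mathcal Z\mathcal Z')^q$ from below, uniformly in $q$. By the Cauchy–Schwarz inequality,
$$\mathbf P\big(\Pi\le2^{-1/q}\mid\mathcal F^n\big)\ge c_M>0\quad\text{on }\mathcal G,\tag{25}$$
with $c_M$ independent of $q$.

*Step 4: a zero–one argument.* The map (2) is injective on positive functions with finite image, by uniqueness of the Laplace transform. So $B$ and $B'$ are proportional at one time if and only if they are proportional at all times. Hence the event $\mathcal D$ that they are not proportional belongs to every $\mathcal F^n$, and it coincides with $\{\mathsf d>0\}$, where $\mathsf d=\|\rho_1-\rho_1'\|_{TV}$.

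By (25),
$$\mathbf P\big(\mathsf d>0,\ \Pi\le2^{-1/q}\big)\ge c_M\big(\mathbf P(\mathcal D)-C/\sqrt M\big).$$
Let $q\to0$. Since $n\le CQ^2q^{-\kappa}$, Lemma 6.1 applies with $u=1/q$. For every $\varepsilon>0$ it gives
$$\mathbf P(0<\mathsf d\le\varepsilon)\ge c_M\big(\mathbf P(\mathcal D)-C/\sqrt M\big).$$
Letting $\varepsilon\to0$ and then $M\to\infty$, we conclude that $\mathbf P(\mathcal D)=0$. ∎

## 7. Stationary measure and related issues

**Lemma 7.1.** *For a sublinear sequence and each $k\ge1$, the functions $B_k^L/B_k^L(0)$ converge locally uniformly in probability. The limits do not depend on the sequence. Up to constant factors they solve (2), and their polymer measure satisfies the bound in (9).*

*Proof.* Take two sublinear sequences, possibly at different times. By Lemma 4.5, the random probability measures $\rho_k^L,\rho_k'^L$ are tight for each $k$. Pass to a subsequence along which they all converge in law, jointly with the kicks, to limits $\rho_k,\rho_k'$.

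For $k\ge1$ and a probability measure $\rho$, put
$$\mathcal T_k\rho(y)=\int\frac{g(z-y)}{(g*A_k)(z)}\,\rho(dz).$$
By (4), the kernel is bounded in $z$, locally uniformly in $y$. So for fixed kicks, $\mathcal T_k$ is continuous from the weak topology to the locally uniform one.

The law of the kicks does not vary along the sequence. Convergence in law is therefore preserved by maps which are measurable in the kicks and continuous in the other variables. Thus the identities
$$B_k^L/B_0^L(0)=\mathcal T_k\rho_{k+1}^L,\qquad\rho_k^L=A_k\,\mathcal T_k\rho_{k+1}^L$$
pass to the limit. The functions $B_k=\mathcal T_k\rho_{k+1}$ solve (2), and their polymer has marginals $\rho_k$. The same holds for $B'$.

The independence required in Theorem 6.2 passes to the limit. So does (9), by lower semicontinuity. Hence $B$ and $B'$ are proportional.

It follows that the difference of the normalised functions for any two sublinear sequences tends to $0$ in probability. Each sequence is therefore Cauchy in probability, and all have the same limit. ∎

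**Proof of Theorem 3.2.** The substitution
$$\psi(t,x)=b\cdot x-\tfrac12|b|^2t+\tilde\psi(t,x-bt)$$
preserves (1) and the law of the kicks. It turns a fixed $\psi^0\in\mathcal H_b$, prescribed at time $-L$, into a sublinear sequence.

By Lemma 7.1 and a shift of time, $[\mathcal S_{m,n}\psi^0]$ has a limit $\Psi_n^b$ as $m\to-\infty$. The limit does not depend on $\psi^0$ and solves the equation. All these functions are smooth and uniformly semiconcave, so their gradients also converge. This proves (ii).

Taking $\psi^0=b\cdot x$, we see that $\nabla\Psi_n^b$ is a function of the earlier kicks which commutes with shifts of space and time. It is therefore stationary, and ergodic in space.

For $b=0$, we have $\nabla\log B_0(0)=\langle X_1\rangle$. This has all moments by (9), and mean zero by the symmetry $x\mapsto-x$. The case of general $b$ follows by the substitution above.

By the ergodic theorem, the gradients of $\varepsilon\Psi_n^b(x/\varepsilon)$ a.s. converge weakly to $b$ in $L_{r,\mathrm{loc}}$, for $r>d$. By Morrey's inequality, these functions converge to $b\cdot x$ locally uniformly. Thus $\Psi_n^b\in\mathcal H_b$, and (i) is proved.

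For (iii), condition on $\psi_m$, which has a fixed law and is independent of the later kicks. By (ii) and dominated convergence,
$$[\mathcal S_{m,n}\psi_m]-[\mathcal S_{m,n}(b\cdot x)]\longrightarrow0$$
in probability as $m\to-\infty$. The first term is $\psi_n$, and the second tends to $\Psi_n^b$. ∎

**Proof of Corollary 3.3.** By a shift of time, (ii) gives the convergence in law and the convergence of differences. Integrating over the initial condition, we get uniqueness of the stationary measure on $\mathcal H_b$.

The argument with Morrey's inequality shows that a homogeneous ergodic velocity with a moment of order $r>d$ has its potential in $\mathcal H_b$, where $b$ is its mean. This gives the last assertion. ∎

## Appendix 1: proofs of Proposition 3.1 and Lemma 5.3

*Proof of Proposition 3.1.* Work in the original space variable and put $p=2\nu\le1$. Split the free partition function according to the unit cubes visited by the path.

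The $p$-th power of the probability of a step between two cubes at distance $r$ is at most $Ce^{-r^2/4}$. The $p$-th power of the weight of a kick is at most the supremum of $e^{-\zeta}$ over a cube, which has a finite mean. Hence $\mathbf Ee^{pF_T}\le C^T$, with $C$ independent of $\nu$. By Jensen's inequality, $2\nu\,\mathbf EF_T\le T\log C$. ∎

*Proof of Lemma 5.3.* Put $\mathsf A=\sum_k\mathbf Ea_k$, and let $X'$ be a second sample from $\mu$.

Differentiate $\mathbf E\log\mathbb E_{\rm walk}\exp(\beta\sum_kV_k(\theta X_k))$ at $\theta=1$ in two ways: by rescaling the walk, and by Gaussian integration by parts. This gives
$$\sum_k\mathbf E\big(|\dot X_k|^2-d\big)=-\frac{\beta^2}2\sum_k\mathbf E\,(X_k-X_k')\cdot\nabla R(X_k-X_k')\le C\mathsf A.\tag{26}$$
For the last inequality, tile $\mathbb R^d$ by cubes so small that $R\ge1/2$ on differences of their points. The Cauchy–Schwarz inequality then gives $\mathbf P(|X_k-X_k'|\le r_0)\le C\,\mathbf Ea_k$. Since $\mathsf A\le T$, (26) proves the second assertion.

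By shear invariance, $\mathbf E\log\langle e^{\xi\cdot\dot X_k}\rangle=|\xi|^2/2$, and the law of the Hessian of $\log\langle e^{\xi\cdot\dot X_k}\rangle$ does not depend on $\xi$. Therefore $\mathbf E\big(\langle|\dot X_k|^2\rangle-|\langle\dot X_k\rangle|^2\big)=d$. By (26),
$$\sum_k\mathbf E|\langle\dot X_k\rangle|^2\le C\mathsf A.$$

Define $\bar{\mathbf P}$ by $d\mathbf P/d\bar{\mathbf P}=e^{\beta^2T/2-F}$. Under $\bar{\mathbf P}$, the steps $\dot X_k$ are standard Gaussian vectors, the fields $\hat V_k=V_k(X_k+\cdot)-\beta R$ are copies of $V_k$, and all of them are independent. In these coordinates,
$$F=\log\int\prod_kg(y_k-y_{k-1}+\dot X_k)\,e^{\beta\hat V_k(y_k)+\beta^2R(y_k)}\,dy,\qquad y_0=0.$$
The gradient of $F$ in $\dot X_k$ is $-\langle\dot X_k\rangle$. Its Cameron–Martin gradient in $\hat V_k$ has squared norm $\beta^2\langle a_k\rangle$.

The Gaussian logarithmic Sobolev inequality [Gr] bounds the relative entropy of $\mathbf P$ with respect to $\bar{\mathbf P}$ by $\frac12\mathbf E|\nabla F|^2$. Thus
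$$\beta^2T/2-\mathbf EF\le C\mathsf A.$$
Since $\mathbf EF/T\to\lambda<\beta^2/2$, the first assertion follows. ∎

## Appendix 2: proof of Lemma 5.4

Let $\mathcal B$ be generated by the kicks, $\tau$, $(X_k)_{k\ge\tau}$ and $S'$. Given $\mathcal B$, the path before $\tau$ is the polymer conditioned to end at $X_\tau$. We have
$$D_t(S\cup S')-D_t(S')=\log\int\frac{A_\tau^S}{A_\tau}\,d\mathfrak m,$$
where $\mathfrak m$ is a $\mathcal B$-measurable probability measure. Namely, it is the law at time $\tau$ of the polymer in the kicks modified on $S'$, conditioned to end at $X_t$ if $t<\infty$.

For $k<\tau$, put
$$B_k(x)=\frac{Z_{k,\tau}(x,X_\tau)}{A_\tau(X_\tau)},\qquad B_k^*(x)=\int\frac{Z_{k,\tau}(x,z)}{A_\tau(z)}\,\mathfrak m(dz),\qquad M_k=\frac{B_k^*(X_k)}{B_k(X_k)}.$$
Given $\mathcal B$, the sequence $M_k$ is a nonnegative martingale with $M_0=1$.

Adding the modifications one at a time, we get
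$$\int\frac{A_\tau^S}{A_\tau}\,d\mathfrak m=1+\sum_{k\in S}\int A_k^{S\cap[1,k)}(x)\big(e^{\beta R(x-X_k)}-1\big)B_k^*(x)\,dx.$$
The same expression with $B_k$ in place of $B_k^*$ equals $e^{D_\tau(S)}$. All terms are nonnegative. So it suffices to show that
$$\mathbf P\Big(\max_{k\in S}\bar M_k>y+y^2\Big)\le Cy^{-1/2}\quad\text{for }y\ge1,\qquad\bar M_k:=\sup_{|x-X_k|\le r_0}\frac{B_k^*(x)}{B_k(x)}.\tag{27}$$

For $k\in I$, put
$$\tilde B_k=g*\big(e^{\beta V_{k+1}}(B_{k+1}^*-yB_{k+1})^+\big),\qquad\epsilon_k=\mathbf E\big[(M_{k+1}-y)^+\mid\mathcal B,X_0,\dots,X_{k-1}\big].$$
Then $B_k^*\le yB_k+\tilde B_k$. Let $\phi=g(\cdot-X_{k-1})B_k$ and $\tilde\phi=g(\cdot-X_{k-1})\tilde B_k$. We have
$$\epsilon_k=\frac{\int e^{\beta V_k}\tilde\phi}{B_{k-1}(X_{k-1})},\qquad\mathsf r_k:=\frac{e^{\beta V_k(X_k)}\phi(X_k)}{B_{k-1}(X_{k-1})}.$$
Here $\mathsf r_k$ is the conditional density of $X_k$ given $\mathcal B$ and the earlier path, evaluated at $X_k$.

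Both $\log\phi+|x|^2$ and $\log\tilde\phi+|x|^2$ are convex. Moreover,
$$\gamma_k:=\nabla\log\phi(X_k)=\mathbf E[\ddot X_k\mid\mathcal B,X_0,\dots,X_k].$$
Apply (4) to $\tilde\phi$, and bound $\phi$ from below using the tangent plane at $X_k$. We obtain
$$\bar M_k\le y+H_k\epsilon_k,\qquad H_k=C\,\mathsf r_k^{-1}\exp\big(2\beta V_k^*+r_0|\gamma_k|\big).$$
Integrating over $X_k$ gives $\mathbf E\,\mathsf r_k^{-1}e^{-|\ddot X_{k-1}|}\le C$. By Lemma 2.3 and the Cauchy–Schwarz inequality, it follows that $\mathbf EH_k^{1/2}\le C$.

Let $\varsigma$ be the first time $k<\tau$ with $M_k>y$, or $\infty$ if there is none. Then $\mathbf P(\varsigma<\infty)\le1/y$. By optional stopping,
$$\sum_{k\in I}\mathbf E[\epsilon_k;\varsigma\ge k]\le\sum_{k\in I}\mathbf E\big[M_{k+1};\ \varsigma\in\{k,k+1\}\big]\le2.$$
Since each $k$ belongs to $S$ with conditional probability at most $5^{-l}$,
$$\mathbf P\Big(\varsigma=\infty,\ \max_{k\in S}\epsilon_k>5^{-l}y\Big)\le\frac2y,$$
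$$\mathbf P\Big(\max_{k\in S}H_k>5^ly\Big)\le C\,10^l\,5^{-3l/2}y^{-1/2}\le Cy^{-1/2}.$$
Together these estimates prove (27). ∎
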